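# The exact smoothness threshold for Fourier uniqueness and interpolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much Sobolev regularity is needed to recover a function from discrete samples of it and of its Fourier transform. The Radchenko–Viazovska formula holds for all even $f$ with $f,\hat f\in H^s$ if and only if $s\ge1$. For the denser nodes $\pm\sqrt{2n/w}$, $w>2$, uniqueness holds if and only if $s$ is at least the Hausdorff dimension of the limit set of the Hecke group $\langle z+w,\,-1/z\rangle$. We find the corresponding threshold for every supercritical pair of Kulikov, Nazarov and Sodin with asymptotically regular gaps.

## 1. Introduction

Write $\hat f(\xi)=\int f(x)e^{-2\pi ix\xi}dx$ and $\langle x\rangle=(1+x^2)^{1/2}$. Fix $1<p,q<\infty$ with $1/p+1/q=1$. Let $\mathcal H^s$ be the Hilbert space with norm
$$\|f\|_s^2=\int\langle x\rangle^{ps}|f(x)|^2dx+\int\langle \xi\rangle^{qs}|\hat f(\xi)|^2d\xi .$$
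Point values of both $f$ and $\hat f$ are defined when $s>s_0:=\max(1/p,1/q)$. For $p=q=2$ we have $\mathcal H^s=\{f: f,\hat f\in H^s\}$ and $s_0=1/2$. A pair of sets $(\Lambda,M)$ is a *uniqueness pair* for a space if $f=0$ is its only element with $f|_\Lambda=0$ and $\hat f|_M=0$.

### Previous results

Radchenko and Viazovska [RV] constructed even Schwartz functions $a_n$ such that
$$f(x)=\sum_{n\ge0}\big(a_n(x)f(\sqrt n)+\hat a_n(x)\hat f(\sqrt n)\big)\tag{1}$$
for every even Schwartz function $f$. The values $a_n(x)$ and $\hat a_n(x)$ grow at most polynomially in $n$. They asked in what generality (1) holds, and proved it when $f,\hat f=O(\langle x\rangle^{-13})$. This hypothesis was weakened in [BRS, Theorem 7.1]. The best uniform bound on the coefficients is $O(n^{1/4}\log^2n)$ (see [BRS, BBRSS]), which by Cauchy–Schwarz gives (1) in $\mathcal H^s$ for $s>2$.

Let $\Lambda=(\lambda_j)_{j\in\mathbb Z}$ and $M=(\mu_j)_{j\in\mathbb Z}$ increase strictly from $-\infty$ to $\infty$. Kulikov, Nazarov and Sodin [KNS] call the pair *supercritical* if
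$$\limsup_{|j|\to\infty}|\lambda_j|^{p-1}(\lambda_{j+1}-\lambda_j)<\tfrac12,\qquad \limsup_{|j|\to\infty}|\mu_j|^{q-1}(\mu_{j+1}-\mu_j)<\tfrac12 .$$
They proved that supercritical pairs are uniqueness pairs for $\{f:f,\hat f\in H^1\}$. For separated supercritical pairs they proved a sampling inequality in $\mathcal H^s$ when $s\ge2s_0$.

In the other direction, Bondarenko and Seip [BS] recently constructed, for $0\le\beta\le1/2$, a nonzero integrable $f=\hat f$ vanishing at all points $\sqrt n/\log^\beta(e+n)$. Their construction takes place in a logarithmic refinement of $\mathcal H^{1/2}$. They left $\beta>1/2$ open, and raised the problem of describing the transition from the theorem of [KNS] to non-uniqueness at low regularity. For $p=2$, these results leave the whole range $1/2<s<1$ undecided.

### New results

**Theorem A.** *Let $p=q=2$.*

1. *Formula (1) holds at every real $x$ for every even $f\in\mathcal H^1$. If $f\in\mathcal H^s$ with $s>1$, its two constituent series converge absolutely.*
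2. *Let $1/2<s<1$ and $\omega^4=1$. The functions $f\in\mathcal H^s$ with $\hat f=\omega f$ and $f(\pm\sqrt n)=0$ for all $n\ge0$ form an infinite-dimensional space.*

In particular, decay of order $\langle x\rangle^{-3/2-\varepsilon}$ of $f$ and $\hat f$ suffices for (1). The grouping of terms in (1) is necessary when $s=1$. Indeed, at $x=0$ the formula is Poisson's, and its two sides can diverge separately in $\mathcal H^1$ by [ST, Theorem 2.1(3)].

Call $(\Lambda,M)$ *$w$-regular* if
$$w|\lambda_j|^{p-1}(\lambda_{j+1}-\lambda_j)\to1,\qquad w|\mu_j|^{q-1}(\mu_{j+1}-\mu_j)\to1\qquad(|j|\to\infty).$$
Call it *strongly $w$-regular* if both errors are $O(|j|^{-c})$ for some $c>0$. Two different positive limits can be made equal by a dilation. A $w$-regular pair is supercritical exactly when $w>2$.

Put $I=[-w/2,w/2]$ and $\psi_p(y)=-\operatorname{sgn}(y)|y|^{1-p}$. For $w>2$, let $s_*=s_*(p,w)$ be the Hausdorff dimension of the limit set of the contractions
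$$\alpha_{k,l}(t)=\psi_p\big(\psi_q(t+kw)+lw\big),\qquad t\in I,\quad k,l\in\mathbb Z\setminus\{0\}.$$
We show below that $s_0<s_*<1$.

For $p=2$ we have $\psi_2(y)=-1/y$. The translates of this limit set by $w\mathbb Z$ then form, up to a countable set, the limit set of the Hecke group $\langle z+w,-1/z\rangle$. For example, $s_*(2,3)\approx0.75$ [So].

**Theorem B.** *Let $(\Lambda,M)$ be $w$-regular with $w>2$.*

1. *If $s>s_*$, then $(\Lambda,M)$ is a uniqueness pair for $\mathcal H^s$. Moreover, for $f\in\mathcal H^s$,*
$$\|f\|_s^2\asymp\sum_{\lambda\in\Lambda}\langle\lambda\rangle^{ps-p+1}|f(\lambda)|^2+\sum_{\mu\in M}\langle\mu\rangle^{qs-q+1}|\hat f(\mu)|^2 .$$
2. *If $s_0<s<s_*$, the space $\{f\in\mathcal H^s:f|_\Lambda=0,\ \hat f|_M=0\}$ is infinite-dimensional.*
3. *If the pair is strongly $w$-regular, it is a uniqueness pair for $\mathcal H^{s_*}$.*

The last theorem describes the bottom of the scale.

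**Theorem C.**

1. *If $\lambda_{j+1}-\lambda_j=o(|\lambda_j|^{1-p})$ and $\mu_{j+1}-\mu_j=o(|\mu_j|^{1-q})$, then $(\Lambda,M)$ is a uniqueness pair for every $\mathcal H^s$ with $s>s_0$.*
2. *For every locally finite set $\Lambda=-\Lambda$ and every $x_0\notin\Lambda$, there is a real, even, continuous $f\in L^1$ with $\hat f=f$, $f|_\Lambda=0$ and $f(x_0)=1$.*

Thus functions as in [BS] exist for every $\beta$, and for $\beta>0$ they cannot lie in any $\mathcal H^s$ with $s>1/2$. We do not determine the threshold for general supercritical pairs with irregular gaps.

### Method

Our starting point is the idea of Saucedo and Tikhonov [ST], which develops that of Kahane and Lemarié-Rieusset [KL]. They replace the Dirac mass at $k$ by a bump of width about $k^{-B}$, and control the high-frequency remainder by periodicity. This cuts the phase plane along the curve $|\xi|=|x|^B$.

We take $B=p-1$, so that the bump width matches the gap between nodes, and compare the energy on the two sides of the cut. The new ingredient is a weight, built from an eigenfunction of a transfer operator, for which this comparison has constant exactly one at $s=s_*$.

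Adding two one-sided inequalities and then bootstrapping follows [KNS]. A phase-space form similar to that of Section 5 was used for a different problem in [WW]. Transfer operators appear in the theory of Heisenberg uniqueness pairs [HM], and Hecke groups appear in Fourier interpolation in [RS].

Besides standard facts, we use three results: formula (1) for Schwartz functions, the uniqueness theorem of [KNS] for Schwartz functions, and Bowen's dimension formula [MU].

## 2. Bumps and the phase plane

Let $\varphi(t)=2^{1/4}e^{-\pi t^2}$, and let $Vf(x,\cdot)$ be the Fourier transform of $f\varphi(\cdot-x)$. Put
$$\varrho=\max(|x|^p,|\xi|^q),\qquad A=\{|\xi|^q\le|x|^p\},\qquad B=\mathbb R^2\setminus A .$$
The marginals of $|Vf|^2$ are $|f|^2*\varphi^2$ and $|\hat f|^2*\varphi^2$. Hence
$$\|f\|_s^2\asymp\iint(1+\varrho)^s|Vf|^2\,dx\,d\xi .$$
The same integral with $-s$ in place of $s$ defines the norm $\|\cdot\|_{-s}$ of the dual space [G, Chapter 11]. Schwartz functions are dense in $\mathcal H^s$, the embedding $\mathcal H^s\subset\mathcal H^{s'}$ is compact for $s>s'$, and $\bigcap_s\mathcal H^s$ is the Schwartz space.

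Since $|V\hat f(\xi,-x)|=|Vf(x,\xi)|$, each statement about $(f,\Lambda,p,A)$ has a counterpart for $(\hat f,M,q,B)$. We refer to this as *symmetry*.

Fix a real $\phi\in C_c^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$. In this section $(\Lambda,M)$ is $w$-regular for some $w>0$. As in [ST], we use bumps of variable width:
$$Ec(t)=\sum_{\lambda\in\Lambda}c_\lambda\,\phi\big(\Delta_\lambda(t-\lambda)\big),\qquad \Delta_\lambda=C_0\langle\lambda\rangle^{p-1}.$$
Here $C_0\ge1$ is so large that the supports are disjoint. Put $\|c\|_{\Lambda,s}^2=\sum\langle\lambda\rangle^{ps-p+1}|c_\lambda|^2$.

**Lemma 1.** *For $s>s_0$ we have $\|Ec\|_s\lesssim\|c\|_{\Lambda,s}$ and $\|f|_\Lambda\|_{\Lambda,s}\lesssim\|f\|_s$.*

*Proof.* Disjointness gives $\int\langle t\rangle^{ps}|Ec|^2\lesssim\|c\|_{\Lambda,s}^2$. It also gives $\|Ec\|_{H^r}^2\lesssim\sum\Delta_\lambda^{2r-1}|c_\lambda|^2$ for integers $r\ge0$, and hence for all $r\ge0$ by interpolation. Take $2r=qs$ and note that $(p-1)(qs-1)=ps-p+1$.

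For the second bound, rescale the local Sobolev embedding. For any $\Delta^{-1}$-separated set of points $\gamma$, this gives
$$\Delta^{qs-1}\sum_\gamma|g(\gamma)|^2\lesssim\int(\Delta^{qs}+|\xi|^{qs})|\hat g|^2 .$$
Apply it to $g=f\varphi(\cdot-x)$ and the set $\Lambda\cap[x-1,x+1]$, with $\Delta\asymp\langle x\rangle^{p-1}$, and integrate in $x$. ∎

An *$\eta$-progression* is a two-sided infinite sequence $\Gamma$ whose gaps lie in $[(1-\eta)/w,(1+\eta)/w]$. Given $r>1/2$, let $\mathcal C_+(\Gamma)=\{g\in H^r:g|_\Gamma=0\}$. Let $\mathcal C_-(\Gamma)\subset H^{-r}$ consist of the finite linear combinations of the Dirac masses $\delta_\gamma$, $\gamma\in\Gamma$.

**Lemma 2.** *Fix a sign. Let $W$ be real and locally Lipschitz, with $|W(t)|+|W'(t)|\lesssim\langle t\rangle^{\pm2r}$. Suppose that $Q(g)=\int W|\hat g|^2$ is nonnegative on $\mathcal C_\pm(w^{-1}\mathbb Z)$. Then there are $C,\kappa>0$ such that, for every $\eta$-progression $\Gamma$ with $0<\eta\le1/2$,*
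$$Q(g)\ge-C\eta^\kappa\|g\|_{H^{\pm r}}^2,\qquad g\in\mathcal C_\pm(\Gamma).$$

*Proof.* Unmarked norms are those of $H^{\pm r}$. For $L\ge1$ and $y\in\mathbb R$, put $g_y=\|\phi\|_{L^2}^{-1}L^{-1/2}\phi((\cdot-y)/L)\,g$. By Plancherel,
$$\int|\hat g_y|^2dy=|\hat g|^2*k_L,\qquad k_L(t)=\|\phi\|_{L^2}^{-2}L|\hat\phi(Lt)|^2 .$$
Since $|W*k_L-W|\lesssim L^{-1}\langle t\rangle^{\pm2r}$, we obtain
$$\int Q(g_y)\,dy=Q(g)+O(L^{-1}\|g\|^2),\qquad\int\|g_y\|^2dy\lesssim\|g\|^2.\tag{2}$$

Fix $y$. Enumerate $\Gamma=(\gamma_k)$ with $\gamma_0$ nearest to $y$, and set $t_k=\gamma_0+k/w$. If $\gamma_k$ or $t_k$ lies in $[y-L,y+L]$, then $|k|\lesssim L$ and $|\gamma_k-t_k|\lesssim\eta L$. Fix $0<\beta<\min(1,r-\frac12)$, so that $\|\delta_a-\delta_b\|_{H^{-r}}\lesssim|a-b|^\beta$.

For the sign $+$, we have $g_y(\gamma_k)=0$, so $|g_y(t_k)|\lesssim(\eta L)^\beta\|g_y\|$. Put
$$g_y^\sharp=g_y-\sum_kg_y(t_k)\,\phi(w(\cdot-t_k)).$$
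For the sign $-$, write $g_y=\sum c_k\delta_{\gamma_k}$. Testing against $\phi(2w(\cdot-\gamma_k))$ gives $|c_k|\lesssim\|g_y\|$. Put $g_y^\sharp=\sum c_k\delta_{t_k}$.

In both cases $g_y^\sharp\in\mathcal C_\pm(\gamma_0+w^{-1}\mathbb Z)$, so $Q(g_y^\sharp)\ge0$ by translation invariance. Also $\|g_y-g_y^\sharp\|\lesssim L^2\eta^\beta\|g_y\|$. Taking $L=\eta^{-\beta/3}$ gives $Q(g_y)\ge-C\eta^{\beta/3}\|g_y\|^2$. Now use (2). ∎

**Localization.** For large $|x|$, put $\phi_x(t)=\phi((t-x)/|x|^{1/2})$. Let $V_0f(x,\cdot)$ be the Fourier transform of $f\varphi(\cdot-x)\phi_x$. We use two facts.

**(L1)** Every Schwartz seminorm of $\varphi(\cdot-x)(1-\phi_x)$ is $O(|x|^{-N})$ for all $N$.

**(L2)** Take the points of $\Lambda$ within distance $|x|^{1/2}$ of $x$, and one more on each side. Multiply them by $|x|^{p-1}$ and continue in both directions with gap $1/w$. The result is an $\eta(x)$-progression $\Gamma_x$, with $\eta(x)\to0$ as $|x|\to\infty$. In the strongly regular case, $\eta(x)=O(|x|^{-c})$ for some $c>0$.

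Define $g$ by $\hat g(t)=V_0f(x,|x|^{p-1}t)$. If $f\in H^r$ vanishes on $\Lambda$, then $g\in\mathcal C_+(\Gamma_x)$. If $f$ is a finite combination of Dirac masses on $\Lambda$, then $g\in\mathcal C_-(\Gamma_x)$.

## 3. The transfer operator

For $w\ge2$ and $s>s_0$, define an operator on $C(I)$ by
$$\mathcal L_{q,s}h(t)=\sum_{k\ne0}|t+kw|^{-qs}\,h\big(\psi_q(t+kw)\big).$$
Define $\mathcal L_{p,s}$ likewise. Both operators preserve evenness.

**Lemma 3.** *Let $w>2$. Then $s_0<s_*<1$, and $s_*\to s_0$ as $w\to\infty$. There are even, strictly positive Lipschitz functions $u,v$ on $I$ with*
$$u=\mathcal L_{q,s_*}v,\qquad v=\mathcal L_{p,s_*}u .$$

*Proof.* This is a standard argument. Since $(p-1)(q-1)=1$,
$$|\alpha_{k,l}'(t)|=|t+kw|^{-q}\,|\psi_q(t+kw)+lw|^{-p}\le(w/2)^{-p-q}<1 .$$
Thus $\mathcal L_s:=\mathcal L_{q,s}\mathcal L_{p,s}$ is given by $\mathcal L_sh=\sum_{k,l}|\alpha_{k,l}'|^s\,h\circ\alpha_{k,l}$. The intervals $\alpha_{k,l}(I)$ lie in $[-1,1]$ and have disjoint interiors. The functions $\log|\alpha_{k,l}'|$ are uniformly Lipschitz on a neighbourhood of $I$.

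By contraction, $\log\mathcal L_s^n1$ is Lipschitz, uniformly in $n$ and in bounded $s$. Hence the sequence $\mathcal L_s^n1(0)$ is multiplicative up to a constant factor. It follows that $\mathcal L_s^n1\asymp e^{nP(s)}$, with the same uniformity, for a number $P(s)$ called the pressure.

The function $P$ is finite, convex and strictly decreasing on $(s_0,\infty)$. It tends to $+\infty$ as $s\downarrow s_0$, because $\mathcal L_s1(0)$ does. For $h=\mathcal L_1^n1$ the ratio $\max h/\min h$ is bounded, so
$$\int_I\mathcal L_1h\le\int_{-1}^1h\le(1-c)\int_Ih .$$
Thus $P(1)<0$, and $P$ has a unique zero, which lies in $(s_0,1)$. Bowen's formula for conformal iterated function systems [MU, Theorem 3.15] says that the limit set has dimension $\inf\{s:P(s)<0\}$. So this zero is $s_*$. For fixed $s>s_0$ we have $\sup_I\mathcal L_s1\to0$ as $w\to\infty$, which gives $s_*\to s_0$.

The averages $n^{-1}\sum_{j<n}\mathcal L_{s_*}^j1$ are even, uniformly Lipschitz, and bounded above and below by positive constants. A uniform limit $u$ of a subsequence is fixed by $\mathcal L_{s_*}$. Put $v=\mathcal L_{p,s_*}u$. ∎

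**Lemma 4.** *Suppose that either $w>2$ and $s_0<s<s_*$, or $w=p=2$ and $1/2<s<1$. Then there are even nonnegative Lipschitz functions $u_1,v_1$, compactly supported in $(-1,1)$, such that*
$$\mathcal L_{q,s}v_1>u_1,\qquad\mathcal L_{p,s}u_1>v_1\qquad\text{on }I.$$

*Proof.* Let $w>2$. Choose an even $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ that equals $1$ at $\psi_p(y)$ and $\psi_q(y)$ for all $|y|\ge w/2$. Put $u_1=\chi u$ and $v_1=\chi v$. Then
$$\mathcal L_{q,s}v_1=\mathcal L_{q,s}v>\mathcal L_{q,s_*}v=u\ge u_1,$$
and the other inequality is symmetric.

Let $w=p=2$. Choose $0<\varepsilon<2^{2-2s}-1$, and for $|t|<1$ put
$$\chi(t)=\min\big\{1,\max\{0,\,1+\varepsilon\log(2-2|t|)\}\big\},\qquad u_1(t)=v_1(t)=\frac{\chi(t)}{1-t^2}.$$
Let $0\le t<1$. With $y=t+2k$, the $k$-th term of $\mathcal L_{2,s}u_1(t)$ is $\chi(1/y)|y|^{2-2s}/(y^2-1)$. The series $\sum_{k\in\mathbb Z}((t+2k)^2-1)^{-1}$ telescopes to zero, so
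$$b:=\sum_{k\ne0,-1}\frac1{(t+2k)^2-1}=\frac1{1-t^2}-\frac1{(1-t)(3-t)}=\frac2{(1+t)(3-t)}\ge\frac12 .$$
For $k\ne0,-1$ we have $|y|\ge2$, and so $\chi(1/y)=1$. For $k=-1$ we use
$$\chi(t)-\chi\Big(\frac1{2-t}\Big)\le\varepsilon\log(2-t)\le\varepsilon(1-t).$$
Together these give
$$\mathcal L_{2,s}u_1(t)-u_1(t)\ge(2^{2-2s}-1)b-\frac{\varepsilon}{3-t}\ge\frac{2^{2-2s}-1-\varepsilon}2>0 .$$
Evenness and continuity extend this bound to $I$. ∎

## 4. Uniqueness

Let $w>2$, $K=w/2$, $t_0=K^{1/q}\in(1,w/2)$ and $r=qs_*/2$. For $|t|\ge1$, put $v^*(t)=|t|^{-qs_*}v(|t|^{1-q})$. By Lemma 3, $u(t)=\sum_{k\ne0}v^*(t+kw)$ on $I$.

**Step 1: an inequality on the line.** Let $g\in H^r$ vanish on $w^{-1}\mathbb Z$. Then $\hat g\in L^1$, and its $w$-periodization has vanishing Fourier coefficients. So $\hat g(t)=-\sum_{k\ne0}\hat g(t+kw)$ almost everywhere. By Cauchy–Schwarz,
$$\frac{|\hat g(t)|^2}{u(t)}\le\sum_{k\ne0}\frac{|\hat g(t+kw)|^2}{v^*(t+kw)}\qquad\text{for a.e. }t\in I .$$
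Integrating gives $\int_I|\hat g|^2/u\le\int_{\mathbb R\setminus I}|\hat g|^2/v^*$.

Choose a smooth $\sigma$ with $0\le\sigma\le1$, equal to $0$ on $[-t_0,t_0]$ and to $1$ outside $I$. The function $W=\sigma/v^*-(1-\sigma)/u$ is at least $-1/u$ on $I$ and equals $1/v^*$ outside $I$. So Lemma 2 applies to it with the sign $+$.

Also $W=-1/u$ on $[-t_0,t_0]$, and $W\le1/v^*$ elsewhere. Hence, if $\eta$ is small and $g\in H^r$ vanishes on an $\eta$-progression,
$$\int_{|t|\le t_0}\frac{|\hat g|^2}u\le(1+C\eta^\kappa)\int_{|t|>t_0}\frac{|\hat g|^2}{v^*}.\tag{3}$$
To absorb the error term we used that $\|g\|_{H^r}^2$ is comparable to the sum of these two integrals.

**Step 2: an inequality in the plane.** Define
$$\Omega=\frac{\varrho^{s_*}}{u(|\xi|/|x|^{p-1})}\ \text{ on }A,\qquad\Omega=\frac{\varrho^{s_*}}{v(|x|/|\xi|^{q-1})}\ \text{ on }B,$$
and let $d\pi_f=\Omega|Vf|^2dx\,d\xi$. Then $\Omega\asymp\varrho^{s_*}$, and the definition respects symmetry. With $\xi=|x|^{p-1}t$, we have $\Omega=|x|^{ps_*}/u(t)$ for $|t|\le1$ and $\Omega=|x|^{ps_*}/v^*(t)$ for $|t|>1$.

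Let $f\in\mathcal H^{s_*}$ vanish on $\Lambda$. We claim that for large $|x|$ and every $N$,
$$\int_{|\xi|^q\le|x|^p}\Omega|Vf|^2d\xi\le\big(1+\varepsilon(|x|^p)\big)\int_{|\xi|^q>K|x|^p}\Omega|Vf|^2d\xi+C_N|x|^{-N}\|f\|_{s_*}^2.\tag{4}$$
Here $\varepsilon(y)\to0$ as $y\to\infty$. In the strongly regular case, $\varepsilon(y)=O(y^{-a})$ for some $a>0$.

Indeed, (3) and (L2) give (4) for $V_0f$, without the last term. By (L1),
$$\int\Omega|Vf-V_0f|^2d\xi\lesssim_N|x|^{-N}\|f\|_{H^r}^2 .$$
To pass from $V_0f$ to $Vf$, use $|z+z'|^2\le(1+|x|^{-1})|z|^2+(1+|x|)|z'|^2$ on both sides.

Now let $m$ be nondecreasing, with $0\le m(y)\le(1+y)^N$. Multiply (4), taken with a larger exponent, by $m(|x|^p)$. Integrate over $|x|^p\ge Y$, where $Y$ is large. On the remaining part of $A$ we have $\varrho<Y$. Therefore
$$\int_Am(\varrho)\,d\pi_f\le\int_{\{Y\le|x|^p<\varrho/K\}}\big(1+\varepsilon(|x|^p)\big)\,m(|x|^p)\,d\pi_f+C_{N,Y}\|f\|_{s_*}^2.\tag{5}$$
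The region on the right lies in $B$.

**Step 3: proof of Theorem B(1).** Let $s=s_*+b$ with $b>0$. Take $m(y)=y^b\min(y,R)^n$ with $n\ge0$ and $R\ge1$. Then $m(\varrho/K)\le K^{-b}m(\varrho)$. Choose $Y$ so that $1+\varepsilon(y)\le K^{b/2}$ for $y\ge Y$. If $f\in\mathcal H^s$ vanishes on $\Lambda$, then (5) gives
$$\int_Am(\varrho)\,d\pi_f\le K^{-b/2}\int_Bm(\varrho)\,d\pi_f+C_n\|f\|_{s_*}^2.\tag{6}$$
Both integrals are finite, and $C_n$ does not depend on $R$.

If also $\hat f|_M=0$, then (6) holds with $A$ and $B$ exchanged. Add the two inequalities, absorb the integrals on the right, and let $R\to\infty$. We find $f\in\mathcal H^{s+n}$ for every $n$. So $f$ is a Schwartz function, and $f=0$ by [KNS].

For the sampling inequality, take $n=0$. Write $\|f\|_A^2$ and $\|f\|_B^2$ for the two integrals in (6). For arbitrary $f\in\mathcal H^s$, the function $f-E(f|_\Lambda)$ vanishes on $\Lambda$. By (6) and Lemma 1,
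$$\|f\|_A\le K^{-b/4}\|f\|_B+C\|f|_\Lambda\|_{\Lambda,s}+C\|f\|_{s_*}.$$
Adding the symmetric inequality gives
$$\|f\|_s\lesssim\|f|_\Lambda\|_{\Lambda,s}+\|\hat f|_M\|_{M,s}+\|f\|_{s_*}.\tag{7}$$

The last term can be dropped. Otherwise there would be unit vectors in $\mathcal H^s$ whose samples tend to zero in norm. A subsequence would converge weakly in $\mathcal H^s$ and strongly in $\mathcal H^{s_*}$. Its limit would be $0$ by uniqueness, contradicting (7). The reverse inequality is Lemma 1. ∎

**Step 4: proof of Theorem B(3).** Let $f\in\mathcal H^{s_*}$ satisfy $f|_\Lambda=0$ and $\hat f|_M=0$. Choose $a>0$ such that $\varepsilon(y)=O(y^{-a})$ both in (4) and in its symmetric version. Take $m(y)=\min(y,R)^a$.

The integrand on the right of (5) is then at most $m(\varrho/K)+C$, with $C$ independent of $R$. Adding (5) to its symmetric version gives
$$\int\big(m(\varrho)-m(\varrho/K)\big)\,d\pi_f\le C\|f\|_{s_*}^2 .$$
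The integrand is nonnegative, and it equals $(1-K^{-a})\varrho^a$ where $\varrho\le R$. Letting $R\to\infty$ gives $f\in\mathcal H^{s_*+a}$. Hence $f=0$ by Step 3. ∎

**Proof of Theorem C(1).** Given $s>s_0$, choose $w>2$ with $s_*(p,w)<s$. Starting from a large positive $\lambda\in\Lambda$, pass repeatedly to the first point of $\Lambda$ beyond $\lambda+w^{-1}\lambda^{1-p}$. Do the same on the negative axis, and likewise for $M$. This selects a $w$-regular subpair, to which Theorem B(1) applies. ∎

## 5. Non-uniqueness

We prove Theorems B(2) and A(2) together. Let $(\Lambda,M)$ be $w$-regular, with $w,p,s$ as in Lemma 4. Put $\Psi=0$ where $\varrho<1$. Elsewhere put
$$\Psi=-\varrho^{-s}u_1(|\xi|/|x|^{p-1})\ \text{ on }A,\qquad\Psi=\varrho^{-s}v_1(|x|/|\xi|^{q-1})\ \text{ on }B .$$
Then $|\Psi|\lesssim(1+\varrho)^{-s}$. Moreover, $\Psi=0$ wherever $|\xi|^q/|x|^p$ is close enough to $1$.

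**Step 1: positivity on Dirac combs.** We claim that there are $c,R>0$ such that
$$\iint\Psi|VT|^2\ge c\|T\|_{-s}^2\tag{8}$$
for every finite linear combination $T$ of the masses $\delta_\lambda$ with $\lambda\in\Lambda$ and $|\lambda|\ge4R$.

Let $W_0(t)=\Psi(1,t)$. This function is Lipschitz, and $|W_0|+|W_0'|\lesssim\langle t\rangle^{-qs}$. By Lemma 4, for $t\in I$,
$$\sum_{k\in\mathbb Z}W_0(t+kw)\ge\mathcal L_{q,s}v_1(t)-u_1(t)\ge c_1>0 .$$
So $W=W_0-c_2\langle t\rangle^{-qs}$ has nonnegative $w$-periodization if $c_2>0$ is small.

For $g\in\mathcal C_-(w^{-1}\mathbb Z)$ the function $\hat g$ is $w$-periodic, and therefore $\int W|\hat g|^2\ge0$. Apply Lemma 2 with the sign $-$ and $2r=qs$. Then use (L2) and the identity $\Psi(x,|x|^{p-1}t)=|x|^{-ps}W_0(t)$. For all large $|x|$ this gives
$$\int\Psi|V_0T|^2d\xi\ge c_3\int(1+\varrho)^{-s}|V_0T|^2d\xi.\tag{9}$$

It remains to compare $V_0T$ with $VT$. Multiplication by a Schwartz function $h$ maps $H^{qs/2}$ into $\mathcal H^s$, with norm at most a Schwartz seminorm $C(h)$. By duality, $\|hT\|_{H^{-qs/2}}\lesssim C(h)\|T\|_{-s}$.

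For $|x|\ge R$, apply this to the function in (L1). For $|x|<R$, apply it to $h=\varphi(\cdot-x)\big(1-\phi(\cdot/(4R))\big)$. This function satisfies $hT=\varphi(\cdot-x)T$, and its seminorms are $O(R^{-N})$ for all $N$. Since $(1+\varrho)^{-s}\lesssim\langle\xi\rangle^{-qs}$, we get
$$\iint(1+\varrho)^{-s}\,\big|VT-\mathbf 1_{|x|\ge R}V_0T\big|^2\lesssim R^{-2}\|T\|_{-s}^2 .$$
Together with (9), this proves (8) for large $R$.

**Step 2: an estimate on the span of the samples.** By symmetry, after enlarging $R$, we have $\iint\Psi|VT'|^2\le-c\|T'\|_{-s}^2$ for every finite linear combination $T'$ of the exponentials $e^{2\pi i\mu t}$ with $\mu\in M$ and $|\mu|\ge4R$.

Define a continuous seminorm on the dual of $\mathcal H^s$ by $[U]^2=\iint(1+\varrho)^s\Psi^2|VU|^2$. Then
$$c\big(\|T\|_{-s}^2+\|T'\|_{-s}^2\big)\le\operatorname{Re}\iint\Psi\,V(T+T')\,\overline{V(T-T')}\le[T+T']\,\|T-T'\|_{-s}.$$
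Let $\mathcal M$ be the closed span of all such $T$ and $T'$. It follows that
$$\|U\|_{-s}\le C[U]\qquad\text{for all }U\in\mathcal M.\tag{10}$$

**Step 3: wave packets on the cut.** The annihilator $\mathcal N\subset\mathcal H^s$ of $\mathcal M$ consists of the functions that satisfy the vanishing conditions at all nodes of modulus at least $4R$. Only finitely many conditions are omitted, so it suffices to show that $\dim\mathcal N=\infty$.

Let $e_n(t)=n^{ps/2}e^{2\pi in^{p-1}t}\varphi(t-n)$. Then
$$|Ve_n(z)|=n^{ps/2}e^{-\pi|z-z_n|^2/2},\qquad z_n=(n,n^{p-1}).$$
Hence $\|e_n\|_{-s}\to1$, and testing against Schwartz functions shows that $e_n\to0$ weakly. Also $\Psi$ vanishes on a disc about $z_n$ of radius $c\min(n,n^{p-1})$, so $[e_n]\to0$.

Suppose that $\mathcal N$ were finite-dimensional. Then the restrictions of the functionals $e_n$ to $\mathcal N$ would tend to zero in norm. Equivalently, $\operatorname{dist}(e_n,\mathcal M)\to0$. This contradicts (10), and Theorem B(2) follows.

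For Theorem A(2), take $w=p=2$ and $\Lambda=M=\{\pm\sqrt n:n\ge0\}$. Then $\mathcal N$ is invariant under the Fourier transform $\mathcal F$. Let $\Pi=\frac14\sum_{j=0}^3\omega^{-j}\mathcal F^j$ be the projection onto the $\omega$-eigenspace.

The function $\Pi e_n$ is a sum of four packets centred at the points $(\pm n,\pm n)$. So $\|\Pi e_n\|_{-s}\to\frac12$ and $[\Pi e_n]\to0$. If $\Pi\mathcal N$ were finite-dimensional, the identity $\langle f,\Pi e_n\rangle=\langle\Pi f,e_n\rangle$ would give $\operatorname{dist}(\Pi e_n,\mathcal M)\to0$. This again contradicts (10). ∎

## 6. The interpolation formula at the endpoint

Now $p=q=2$. Fix $x\in\mathbb R$; constants may depend on $x$. We need the following mean-square bound, whose order is attained at $x=0$.

**Proposition 5.** *For $N\ge1$,* $\ \sum_{n\le N}\big(|a_n(x)|^2+|\hat a_n(x)|^2\big)\lesssim\sqrt N$.

*Proof.* As in [RV, BRS], we study a generating function through its functional equation. The gain comes from cancellation near the points $\pm1$.

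Fix $\epsilon=\pm1$. For $\operatorname{Im}\tau>0$, put
$$F(\tau)=\sum_{n\ge0}\big(a_n(x)+\epsilon\hat a_n(x)\big)e^{\pi in\tau},\qquad j(\tau)=-\epsilon(\tau/i)^{-1/2}.$$
Apply (1) to the Fourier eigenfunction $t\mapsto e^{\pi i\tau t^2}-j(\tau)e^{-\pi it^2/\tau}$. This gives
$$F(\tau)=j(\tau)F(-1/\tau)+G(\tau),\qquad G(\tau)=e^{\pi i\tau x^2}-j(\tau)e^{-\pi ix^2/\tau}.\tag{11}$$
The function $F$ is $2$-periodic and is $O(1+(\operatorname{Im}\tau)^{-C})$. Both $j$ and $G$ extend holomorphically to the discs $|\tau\mp1|<1$. The source of the cancellation is that $j(\pm1)=-\epsilon e^{\pm\pi i/4}\ne1$.

*Step 1: $F$ is bounded on $\mathcal D=\{\operatorname{Im}\tau>0,\ |\operatorname{Re}\tau|\le1,\ |\tau|\ge1\}$.*

Only the cusps $\pm1$ need attention. By periodicity, it suffices to bound $F(1-1/\zeta)$ for $|\operatorname{Re}\zeta|\le\frac12$ and $\operatorname{Im}\zeta\ge3$. Put
$$\Phi(\zeta)=\zeta^{-1/2}F(1-1/\zeta),\qquad\gamma(\zeta)=\zeta^{-1/2}G(1-1/\zeta),\qquad\nu=j(1).$$
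Then (11) becomes $\Phi(\zeta)=\nu\Phi(\zeta-1)+\gamma(\zeta)$.

For $\operatorname{Im}\zeta>2$ we have $|\gamma|\lesssim|\zeta|^{-1/2}$ and $|\gamma'|\lesssim|\zeta|^{-3/2}$. The partial sums of $\sum\nu^k$ are bounded. By Abel summation, $\Phi_0(\zeta)=\sum_{k\ge0}\nu^k\gamma(\zeta-k)$ converges locally uniformly and is $O((\operatorname{Im}\zeta)^{-1/2})$.

The holomorphic function $\Phi-\Phi_0$ is multiplied by $\nu$ under $\zeta\mapsto\zeta+1$. Write $\nu=e^{2\pi i\alpha}$ with $0<\alpha<1$. Then $\Phi-\Phi_0=\sum_{n\in\mathbb Z}h_ne^{2\pi i(n+\alpha)\zeta}$. Polynomial growth in the strip forces $h_n=0$ for $n<0$, so this difference decays exponentially. Hence $\zeta^{1/2}\Phi(\zeta)$ is bounded in the strip, as required.

*Step 2: reduction to $\mathcal D$.*

Let $|\operatorname{Re}\tau_0|\le1$. As long as $|\tau_k|<1$, choose $\tau_{k+1}\in-1/\tau_k+2\mathbb Z$ with $|\operatorname{Re}\tau_{k+1}|\le1$. The heights $y_k=\operatorname{Im}\tau_k$ increase strictly within an $SL_2(\mathbb Z)$-orbit, so the process ends at some $\tau_m\in\mathcal D$.

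Put $J_k=j(\tau_0)\cdots j(\tau_{k-1})$. Then $|J_k|=(y_k/y_0)^{1/4}$ is increasing, and
$$F(\tau_0)=J_mF(\tau_m)+\sum_{k<m}J_kG(\tau_k).\tag{12}$$
We show that the sum is $O(|J_m|)$. Call an index $k<m$ *near* if $\tau_k$ is within distance $1/10$ of $1$ or $-1$, and *far* otherwise.

A far index satisfies $|\tau_k|\le29/30$ or $y_k\ge1/30$. In the first case $|J_{k+1}|\ge(30/29)^{1/2}|J_k|$. The second case occurs $O(1)$ times. Indeed, each later height equals $y_k/|c\tau_k+d|^2$ for integers $c,d$ with $|c\tau_k+d|<1$, and there are $O(1)$ such pairs when $y_k\ge1/30$. Consequently
$$\sum_{k\text{ far}}|J_{k+1}|\lesssim|J_m|.\tag{13}$$
Since $|J_kG(\tau_k)|\le2|J_{k+1}|$, this handles the far terms.

Consider a maximal run $a\le k\le b$ of near indices. Suppose $\tau_a$ is near $1$; the other case is symmetric. If $\tau_k$ is near $1$, then either $k+1=m$, or $\tau_{k+1}=2-1/\tau_k$ lies within $1/9$ of $1$. So the whole run stays near $1$.

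Along the run, $\zeta_k=1/(1-\tau_k)$ satisfies $|\zeta_k|\ge10$, and $\zeta_{k+1}=\zeta_k-1$ for $a\le k<b$. Hence
$$\sum_{a\le k<b}|\tau_{k+1}-\tau_k|=\sum_{a\le k<b}|\zeta_k\zeta_{k+1}|^{-1}\lesssim1 .$$
The function $H=G/(1-j)$ is bounded and Lipschitz on $|\tau-1|\le1/10$. Abel summation therefore gives
$$\Big|\sum_{k=a}^bJ_kG(\tau_k)\Big|=\Big|\sum_{k=a}^b(J_k-J_{k+1})H(\tau_k)\Big|\lesssim|J_{b+1}| .$$
The index $b+1$ is far or equals $m$. By (13), all the runs together contribute $O(|J_m|)$. With (12) and Step 1, we conclude that $|F(\tau_0)|\lesssim|J_m|$.

*Step 3: comparison with the theta function.*

Let $\theta(\tau)=\sum_{k\in\mathbb Z}e^{\pi ik^2\tau}$. Its transformation law gives $|\theta(\tau_0)|=|J_m|\,|\theta(\tau_m)|$. If $y_m\ge1$, then $|\theta(\tau_m)|\ge\frac12$. Otherwise $|J_m|\le y_0^{-1/4}$. In either case,
$$|F(\tau)|\lesssim(\operatorname{Im}\tau)^{-1/4}+|\theta(\tau)| .$$
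Parseval's identity on the line $\operatorname{Im}\tau=1/N$ now gives $\sum_{n\le N}|a_n(x)+\epsilon\hat a_n(x)|^2\lesssim\sqrt N$. Add the estimates for the two signs. ∎

**Proof of Theorem A(1).** Let $S_Nf$ be the sum of the terms with $n\le N$ in (1). By Lemma 1,
$$\sum_n(1+n)^{s-1/2}\big(|f(\sqrt n)|^2+|\hat f(\sqrt n)|^2\big)\lesssim\|f\|_s^2\qquad(s>\tfrac12).$$
We combine this with Proposition 5 by Cauchy–Schwarz on dyadic blocks. For $\frac12<s<1$ this gives
$$|S_Nf|\lesssim N^{(1-s)/2}\|f\|_s.\tag{14}$$
For $s>1$ it shows that both series in (1) converge absolutely and define continuous functionals on $\mathcal H^s$. By density, (1) holds for even $f\in\mathcal H^s$. The same estimate applied to the tail gives
$$|S_Nf-f(x)|\lesssim N^{(1-s)/2}\|f\|_s\qquad(s>1).\tag{15}$$

At the endpoint we prove, as in [ST], that the matched partial sums are uniformly bounded. Recall that $\|f\|_s^2\asymp\sum_k(1+k)^s|\langle f,h_k\rangle|^2$, where $h_k$ are the Hermite functions. Let $f\in\mathcal H^1$ be even, and let $f_N$ be its projection onto the span of $h_0,\dots,h_N$. Then $f_N$ is even, and
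$$\|f-f_N\|_{3/4}\lesssim N^{-1/8}\|f\|_1,\qquad\|f_N\|_{5/4}\lesssim N^{1/8}\|f\|_1,\qquad|f_N(x)|\lesssim\|f\|_1 .$$
By (14) and (15),
$$|S_Nf|\le|S_N(f-f_N)|+|S_Nf_N-f_N(x)|+|f_N(x)|\lesssim\|f\|_1,$$
uniformly in $N$. Since $S_Nf\to f(x)$ on the dense subspace of even Schwartz functions, the same holds for all even $f\in\mathcal H^1$. ∎

## 7. Integrable functions

We prove Theorem C(2) by successive corrections with narrow bumps, in the spirit of Katznelson's counterexample to the Poisson formula [K]. Let $\mathcal A$ be the Wiener algebra, with norm $\|h\|_{\mathcal A}=\|\hat h\|_{L^1}$. Put $\Lambda'=\Lambda\cup\{\pm x_0\}$.

**Claim.** *For every even $h\in\mathcal A$ and every $\varepsilon>0$, there is an even $g$ with $g=h$ on $\Lambda'$, $\|g\|_{\mathcal A}\le4\|h\|_{\mathcal A}$ and $\|g\|_{L^1}\le\varepsilon$.*

Let $Z\subset\mathbb R$ be finite and nonempty. A large box $P$ in the free abelian group generated by $Z$ satisfies $\#(Z+P)\le4\,\#P$. Put $U=P+(-\eta,\eta)$. For small $\eta$ we have $|Z+U|\le4|U|$. The function
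$$k=|U|^{-1}\,\mathbf 1_{Z+U}*\mathbf 1_{-U}$$
equals $1$ on $Z$. By Cauchy–Schwarz and Plancherel, $\|k\|_{\mathcal A}\le2$. Also $\|k\|_{L^1}=|Z+U|\to0$ as $\eta\to0$.

Compactly supported functions are dense in $\mathcal A$. So we can write $h=\sum h_j$ with each $h_j$ compactly supported and $\sum\|h_j\|_{\mathcal A}\le2\|h\|_{\mathcal A}$. Choose $k_j$ as above, equal to $1$ on the finite set $\Lambda'\cap\operatorname{supp}h_j$, with $\sum\|h_jk_j\|_{L^1}\le\varepsilon$. The even part of $\sum h_jk_j$ proves the claim.

Now take an even $h\in C_c^\infty$ that vanishes on $\Lambda$ and has $h(x_0)=1$. The claim yields even functions $g_0,g_1,\dots$ such that $g_0=h$ and $g_{n+1}=-\hat g_n$ on $\Lambda'$, with
$$\|g_n\|_{L^1}\le2^{-n},\qquad\|\hat g_{n+1}\|_{L^1}\le4\|g_n\|_{L^1}.$$
The series $f=\sum_{n\ge0}(g_n+\hat g_n)$ converges both in $L^1$ and in $\mathcal A$. Its sum is even and continuous, and satisfies $\hat f=f$. On $\Lambda'$ the series telescopes to $h$. The real part of $f$ has all the required properties. ∎
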